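\documentclass[10pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Tail}{\mathcal T}
\newcommand{\Qf}{\mathfrak Q_f}
\newcommand{\ent}{\mathsf h}
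\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title{The Gaussian free field limit of gradient Gibbs measures\\ with monotone or convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider gradient interface models on $\Z^d$, $d\ge2$, whose potential $V\colon\R\to[0,\infty]$ is even, non-decreasing on $[0,\infty)$, and satisfies $0<\int\e^{-V}<\infty$. We prove that every shift-invariant ergodic gradient Gibbs measure with zero tilt and a finite moment of some order $p>d-1$ scales to a non-degenerate Gaussian free field, and that such measures exist. This removes all assumptions on the smoothness, curvature and rate of increase of $V$ from a theorem of Buchholz, Cotar and Schweiger. If $V$ is convex, the result holds at every tilt in the interior of the allowed range. We also obtain variance bounds of Gaussian order, and show by an example that monotonicity cannot be omitted.

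The proofs reduce both cases to uniformly random Lipschitz functions with random Lipschitz constants, and homogenise vector fields that are tangent to the polytope of such functions.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

A gradient interface model is a random height function $\phi\colon\Z^d\to\R$ with the formal law
\[
\frac1Z\exp\Big(-\sum_b V(\nabla_b\phi)\Big)\prod_{x\in\Z^d}\d\phi(x).
\]
The sum runs over the bonds $b=(x,x+e_i)$, and the inverse temperature has been absorbed into the potential $V$. Precise definitions are in Section~\ref{s:definitions}. By analogy with Donsker's theorem, the field is expected to converge on large scales to a Gaussian free field (GFF) under very mild assumptions on $V$.

Buchholz, Cotar and Schweiger \cite[Theorem 1.5 and Corollary 1.8]{BCS} recently proved this at zero tilt for even $V\in C^2(\R)$ such that
\begin{equation}\label{e:BCS}
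V'(s)\ge\alpha s\quad\text{for }s\ge0,\qquad -M\le V''\le C,
\end{equation}
where $\alpha>0$. They write $\e^{-V}$ as a mixture of weights whose potentials have second derivative bounded away from $0$ and $\infty$, and they discuss each of the three inequalities in \eqref{e:BCS} as an obstacle to going further. The purpose of this paper is to remove all three. It is enough that $\e^{-V}$ is a bounded, symmetric, unimodal and integrable function.

\subsection{Scaling limit and fluctuation bounds}

\subsubsection*{New results}

\begin{definition}
A \emph{monotone potential} is an even function $V\colon\R\to[0,\infty]$ that is non-decreasing on $[0,\infty)$ and satisfies $0<\int_\R\e^{-V}<\infty$. A tilt $u\in\R^d$ is \emph{admissible} if $u=0$, or if $V$ is convex and each $u_i$ lies in the interior of $\{V<\infty\}$. A \emph{phase with tilt $u$} is a shift-invariant ergodic gradient Gibbs measure $\mu$ under which $\eta=\nabla\phi$ satisfies $\E_\mu\eta_{(x,x+e_i)}=u_i$ and $\E_\mu|\eta_b|^p<\infty$ for some $p>d-1$.
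\end{definition}

For $f\in C_c^\infty(\R^d,\R^d)$ and a symmetric positive-definite matrix $q$, let
\begin{equation}\label{e:observable}
F_\eps=\eps^{d/2}\sum_{x\in\Z^d}\sum_{i=1}^df_i(\eps x)\big(\eta_{(x,x+e_i)}-u_i\big),\qquad
\Qf=\sup_{h\in C_c^\infty(\R^d)}\int_{\R^d}\big(2f\cdot\nabla h-\nabla h\cdot q\nabla h\big).
\end{equation}
Thus $\Qf=(\nabla\cdot f,(-\nabla\cdot q\nabla)^{-1}\nabla\cdot f)_{L^2}$ is the variance of the corresponding observable of the continuum GFF.

\begin{theorem}\label{t:main}
Let $d\ge2$, let $V$ be a monotone potential, and let $u$ be an admissible tilt.
\begin{itemize}
\item[(a)] There is at least one phase with tilt $u$. If $V$ is convex, there is exactly one.
\item[(b)] For every phase $\mu$ with tilt $u$ there is a symmetric positive-definite matrix $q$ with the following property. For every $f\in C_c^\infty(\R^d,\R^d)$, as $\eps\to0$, $F_\eps$ converges in law to $\mathcal N(0,\Qf)$ and $\E_\mu F_\eps^2\to\Qf$.
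\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] Theorem~\ref{t:main} extends \cite[Theorem 1.5]{BCS}. The potentials there are monotone up to an additive constant, and the measures there have all moments by \cite[Theorem 1.6(b)]{BCS}. For those potentials, the uniform exponential bound in the latter result upgrades convergence in law to convergence of Laplace transforms.
\item[(b)] The potential may have jumps, flat parts and hard walls, and it may grow arbitrarily fast. It may also grow as slowly as $(1+\delta)\log|s|$. So, in contrast to $d=1$, the weight $\e^{-V}$ need not have a finite variance or even a finite mean.
\item[(c)] The convex case includes $V(s)=|s|^r$ for all $r\ge1$ at every tilt. It also includes the hammock potential ($V=0$ on $[-1,1]$ and $V=\infty$ elsewhere) at every $u\in(-1,1)^d$. If $V$ is convex and $u=0$, uniqueness makes the phase invariant under lattice symmetries, so $q$ is a multiple of the identity. For non-convex $V$ uniqueness can fail \cite{BK}.
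\end{itemize}
\end{remark}

An ingredient of the proof is the following estimate. Here $\mu_{N,u}$ is the Gibbs measure with tilt $u$ on the torus of side $N$.

\begin{theorem}\label{t:variance}
In the setting of Theorem~\ref{t:main} there is $C=C(d,V,u)$ such that, under every phase with tilt $u$ and under every $\mu_{N,u}$,
\[
\Var\Big(\sum_bf_b\eta_b\Big)\le C\sum_bf_b^2\qquad\text{for all finitely supported }(f_b).
\]
\end{theorem}

Optimising over unit flows $f$ bounds $\Var(\phi(x)-\phi(0))$ by a multiple of the effective resistance between $0$ and $x$. This gives $C\log(1+|x|)$ if $d=2$, and $C$ if $d\ge3$.

Finally, Theorem~\ref{t:main}(b) is false for general even potentials, even at zero tilt.

\begin{proposition}\label{p:counter}
For every $d\ge2$ there are an even potential $V$ with $\e^{-V}\in C_c^\infty(\R)$, a phase with zero tilt and bounded gradients, and $f\in C_c^\infty(\R^d,\R^d)$, such that $(F_\eps)$ is not tight as $\eps\to0$.
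\end{proposition}

\subsubsection*{State of the art}

For $0<c\le V''\le C$ the scaling limit is due to Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS}. Miller \cite{Miller} treated planar domains. Andres and Taylor \cite{AT} relaxed the upper bound on $V''$ while keeping $\inf V''>0$. Mixtures of Gaussian weights were treated by Biskup and Spohn \cite{BS} and Ye \cite{Ye}, and the potential $|s|$ by Armstrong and Wu \cite{AW}. There are also perturbative results for non-convex potentials at high and low temperature, for example \cite{CD,Hilger}. These allow some non-monotone potentials and non-zero tilts, and are not contained in Theorem~\ref{t:main}. The closest non-perturbative result is \cite{BCS}.

For the hammock potential on the planar triangular lattice, the recent preprint \cite{OpenAI} proves convergence to the Dirichlet GFF in smooth domains, together with an $\mathrm{SLE}_4$ limit. For that model these conclusions are stronger than ours. The constants there are described by a stationary tangent-flux coefficient, and we claim no priority for the use of tangent fields in the planar hammock model. No result of \cite{OpenAI} is used below.

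Variance bounds for general potentials were conjectured by Brascamp, Lieb and Lebowitz \cite{BLL}, who proved them when $\inf V''>0$. Magazinov and Peled \cite{MagP} covered convex $V$ with $V''>0$ almost everywhere, and Dario \cite{Dario} covered a class of degenerate convex potentials of superquadratic growth. Sellke \cite{Sellke} proved localisation when $V'(s)\ge\min(\delta s,(1+\delta)/s)$ for $s>0$. Logarithmic lower bounds in $d=2$, including for the hammock potential, are in \cite{MilP}. For convex $V$, existence and uniqueness of the ergodic measure of minimal free energy with a given tilt go back to Sheffield \cite{Sheffield}. We include a proof of the version in Theorem~\ref{t:main}(a) because it comes at little extra cost.

\subsubsection*{Outline of the proofs}

As in \cite{BK,BS,BCS}, we extend the Gibbs measure by auxiliary variables $\kappa_b$. We use the layer-cake decomposition of $\e^{-V}$ (compare \cite[Proposition 1.4]{BCS}). Given $\kappa$, the field is then uniformly distributed subject to $|\eta_b|\le\kappa_b$. For convex $V$ and any tilt, the difference of two independent copies has the same structure once their sum is given. This is the set-up of Sheffield's cluster swapping \cite{Sheffield}. Cram\'er's decomposition theorem transfers a Gaussian limit from the difference to a single copy. Both reductions are described in Section~\ref{s:extended}.

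In Section~\ref{s:symmetry} we use the equality case of the Brunn--Minkowski inequality to show that the field is symmetric given $\kappa$ and the tail. In Section~\ref{s:local} we bound its local densities. These bounds play the role of the estimates on nearly saturated bonds in \cite{MilP,CAP}.

The Helffer--Sj\"ostrand equation \cite{HS,NS} is replaced by the Neumann problem on the polytope of allowed configurations, a familiar device in convex geometry (see e.g.\ \cite{Klartag}). The resulting energy contains no conductances. The interaction is felt only through the condition that a vector field be tangent to the polytope. The central estimate, in Section~\ref{s:tangent}, is that this condition alone makes the energy coercive. As in \cite{MagP}, we work with a percolating set of good bonds, and we cross its holes by a maximum principle.

In Section~\ref{s:scaling} we homogenise the energy by weak compactness. This shows that $F_\eps$ is close in $L^2$ to the divergence of a tangent field built from correctors. Integration by parts then yields Stein's equation for the normal law. Section~\ref{s:proofs} assembles the proofs.

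\subsection{Limitations and possible extensions}

Non-zero tilt for non-convex potentials, which is raised in \cite{BS,BCS}, is not settled here. Proposition~\ref{p:counter} uses hard constraints, so it does not decide the question for finite non-monotone potentials. In $d=2$ our moment assumption is weaker than the second moment assumed in \cite{BCS}. In $d\ge3$ we do not know whether a second moment suffices for every monotone potential. The assumption is needed only in Step 1 of the proof of Proposition~\ref{p:symmetry}. Finally, we prove neither pointwise decay of covariances nor scaling limits in bounded domains.

\section{Extended gradient Gibbs measures}\label{s:extended}

\subsection{Definitions and notation}\label{s:definitions}

For a bond $b=(x,x+e_i)$ let $\nabla_b\phi=\phi(x+e_i)-\phi(x)$ and $u_b=u_i$. A gradient field is a field of the form $\eta=\nabla\phi$, and shifts act by $(\tau_z\eta)_b=\eta_{b+z}$. A bond \emph{touches} $\Lambda\subset\Z^d$ if it has an endpoint in $\Lambda$, and $b\subset\Lambda$ means that both endpoints are in $\Lambda$. Sets of bonds are regarded as graphs. We write $\partial\Lambda$ for the outer vertex boundary and $\Lambda_L=[-L,L]^d\cap\Z^d$. Constants $c,C>0$ may change from line to line.

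A law on gradient fields is a \emph{gradient Gibbs measure} if the following holds for every finite $\Lambda$. Given $\phi|_{\Lambda^c}$ modulo constants, the vector $\phi|_\Lambda$ has a density proportional to $\prod_{b\text{ touches }\Lambda}\e^{-V(\nabla_b\phi)}$. On $\T_N=(\Z/N\Z)^d$, $N\ge4$, let $\mu_{N,u}$ be the law of $(u_b+\nabla_b\phi)_b$ when $\phi$, taken modulo constants, has density proportional to $\prod_b\e^{-V(u_b+\nabla_b\phi)}$. By subtracting a constant and changing $V(0)$, we always normalise a monotone potential so that $V(0)=V(0+)=0$.

We use two classical inequalities \cite[Section 7.1]{Schneider}. The Brunn--Minkowski inequality says that convex bodies $K,K'\subset\R^k$ of positive volume satisfy $|\frac12(K+K')|\ge\sqrt{|K||K'|}$, with equality only if $K'$ is a translate of $K$. The Pr\'ekopa--Leindler inequality says that non-negative measurable functions with $w(\frac{x+y}2)\ge\sqrt{w_1(x)w_2(y)}$ for all $x,y$ satisfy $\int w\ge(\int w_1\int w_2)^{1/2}$. We also use that log-concavity is preserved by marginals and weak limits.

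\begin{lemma}\label{l:sublinear}
Let $g=\nabla\psi$ be a stationary integrable gradient field. Let $m_i$ be the conditional expectation of $g_{(0,e_i)}$ given the shift-invariant events. Then $\E|\psi(x)-\psi(0)-m\cdot x|=o(|x|)$.
\end{lemma}

\begin{proof}
By the ergodic theorem, $n^{-1}(\psi(ne_i)-\psi(0))$ converges in $L^1$. A shift by $e_j$ changes it by $n^{-1}(g_{(ne_i,ne_i+e_j)}-g_{(0,e_j)})$. So the limit is invariant under all shifts, and equals $m_i$. Now move from $0$ to $x$ one coordinate at a time.
\end{proof}

We write $\ent(X)$ for differential entropy. For convex $V$, let $B_V(s,a)=V(s)-V(a)-V'(a)(s-a)\ge0$. This is defined for almost every $a$ with $V(a)<\infty$. With an empty sum, the next lemma is a well-known bound (see \cite{BM}).

\begin{lemma}\label{l:entropy}
Let $X$ have density $\e^{-W}$ on $\R^k$, where $W=W_0+\sum_jV\circ l_j$. Assume that $W_0\colon\R^k\to(-\infty,\infty]$ and $V$ are convex, and that the $l_j$ are finitely many non-constant affine functions. Then, for every $y\in\R^k$,
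\[
W(y)\ge\ent(X)-k+\sum_j\E B_V\big(l_j(y),l_j(X)\big).
\]
\end{lemma}

\begin{proof}
We may assume $W(y)<\infty$. The entropy $\ent(X)=\E W(X)$ is finite by log-concavity. Let $X_t=(1-t)X+ty$, and let
\[
\Delta_{j,t}=(1-t)V(l_j(X))+tV(l_j(y))-V(l_j(X_t))\ge0.
\]
Positivity of relative entropy and convexity of $W_0$ give
\[
\ent(X)+k\log(1-t)=\ent(X_t)\le\E W(X_t)\le(1-t)\ent(X)+tW(y)-\sum_j\E\Delta_{j,t}.
\]
Subtract $\ent(X)$, divide by $t$, and let $t\downarrow0$ using Fatou's lemma.
\end{proof}

\subsection{Hammock models}

Given $\kappa_b\in(0,\infty)$, call $\psi$ \emph{$\kappa$-Lipschitz} if $|\nabla_b\psi|\le\kappa_b$ for all $b$. The pointwise median of three $\kappa$-Lipschitz functions is $\kappa$-Lipschitz.

Consider configurations $\omega=(\eta,\kappa,\zeta)$, where $\eta=\nabla\phi$ for a $\kappa$-Lipschitz $\phi$, and the $\zeta_b$ are real marks. Let $\F^\Lambda$ be generated by $\kappa$, $\zeta$ and $\phi|_{\Lambda^c}$ modulo constants, and let $\Tail=\bigcap_{\Lambda\text{ finite}}\F^\Lambda$. Let $K_\Lambda\subset\R^\Lambda$ be the polytope of $\kappa$-Lipschitz extensions of $\phi|_{\Lambda^c}$. On the torus we allow $\Lambda=\T_N$, and then $K_\Lambda$ consists of the $\kappa$-Lipschitz functions with sum zero.

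\begin{definition}
A \emph{hammock model} on $\Z^d$ or $\T_N$ is a shift-invariant law $\P$ of $\omega$ such that, for every finite $\Lambda$, $K_\Lambda$ has positive volume almost surely and $\phi|_\Lambda$ is uniform on $K_\Lambda$ given $\F^\Lambda$. The model is \emph{centred} if, given $\Tail$, the law of $\eta$ is symmetric and has log-concave finite-dimensional marginals.
\end{definition}

Every hammock model on the torus is centred. The \emph{slack} $s_b=\kappa_b-|\eta_b|$ is almost surely positive. We write $d_\kappa$ and $d_s$ for the path metrics with bond lengths $\kappa_b$ and $s_b$.

We use two constructions, on $\Z^d$ or on the torus.
\begin{itemize}
\item[(A)] Let $V$ be monotone, and let $\mu$ be a shift-invariant gradient Gibbs measure or $\mu_{N,0}$. Take $\eta\sim\mu$, $\zeta=0$ and $U_b=V$.
\item[(B)] Let $V$ be monotone and convex. Let $\mu,\mu'$ be shift-invariant gradient Gibbs measures, or let both be $\mu_{N,u}$. Take independent $\xi\sim\mu$ and $\xi'\sim\mu'$, and set
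\[
\eta=\xi-\xi',\qquad\zeta=\xi+\xi',\qquad U_b(t)=V\Big(\frac{\zeta_b+t}2\Big)+V\Big(\frac{\zeta_b-t}2\Big).
\]
\end{itemize}
In both cases $U_b$ is even, non-decreasing on $[0,\infty)$, and tends to infinity. Given $\zeta$, the field $\eta$ is Gibbs for the potentials $U_b$. Take independent standard exponential variables $Z_b$, and define
\[
\lambda_b=U_b(\eta_b)+Z_b,\qquad\kappa_b=\sup\{t:U_b(t)\le\lambda_b\}.
\]
Given $\zeta$ and $\phi|_{\Lambda^c}$, the joint density of $\phi|_\Lambda$ and the $\lambda_b$ on bonds touching $\Lambda$ is proportional to $\prod_b\1\{U_b(\eta_b)\le\lambda_b\}\e^{-\lambda_b}$. Hence the law of $(\eta,\kappa,\zeta)$ is a hammock model. We call it the \emph{extension} of $\mu$ in case (A), and of $(\mu,\mu')$ in case (B). Since the $Z_b$ are i.i.d., it is ergodic whenever $\mu$, respectively $\mu\otimes\mu'$, is.

In case (A), let $\rho$ be the probability measure on $(0,\infty)$ with $\rho((t,\infty))=\e^{-V(t+)}$. It has finite mean $\frac12\int\e^{-V}$. By construction,
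\begin{equation}\label{e:rho}
\text{given $\eta$, the $\kappa_b$ are independent with laws }\rho\big(\,\cdot\mid(|\eta_b|,\infty)\big).
\end{equation}
In particular $\P(\kappa_b<t\mid\eta)\le\rho((0,t))$.

\section{Symmetry of the conditional measures}\label{s:symmetry}

The following proposition replaces the uniqueness theorem for disordered Gibbs measures that is used in \cite{BCS}.

\begin{proposition}\label{p:symmetry}
A hammock model on $\Z^d$ is centred if it satisfies the following two conditions.
\begin{itemize}
\item[(F1)] $\E|\eta_b|^p<\infty$ for some $p>d-1$, and $\E|\phi(x)-\phi(0)|=o(|x|)$.
\item[(F2)] For each $\theta>0$ there is $t>0$ such that $\P(\kappa_b<t\ \forall b\in A)\le\theta^{|A|}$ for all finite forests $A$.
\end{itemize}
\end{proposition}

\begin{proof}
By backward martingale convergence, the marginals given $\Tail$ are weak limits of those given $\F^{\Lambda_L}$. So they are log-concave. Let $G$ be an odd continuous function of $(\eta_b)_{b\in H}$, where $H$ is finite and $|G|\le1$. It remains to show that $\E(G\mid\Tail)=0$.

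\medskip
\textbf{Step 1: Flat extensions.}
A self-avoiding path with $n$ bonds and $\kappa$-length less than $tn/2$ has at least $n/2$ bonds with $\kappa_b<t$. By (F2) and a union bound, there is $c>0$ such that
\begin{equation}\label{e:fpp}
\P\big(d_\kappa(0,\Lambda_{n-1}^c)<cn\big)\le\e^{-n}\qquad\text{for all }n\ge1.
\end{equation}

Let $S_n=\Lambda_n\setminus\Lambda_{n-1}$. By (F1), $n^{1-d}\sum_{b\subset S_n}|\eta_b|^p$ has bounded expectation, while the expectation of $n^{-d}\sum_{x\in S_n}|\phi(x)-\phi(0)|$ tends to zero. On a $(d-1)$-dimensional cube, $W^{1,p}$ embeds compactly into the continuous functions. So $\|w\|_\infty\le\theta\|\nabla w\|_p+C_\theta\|w\|_1$ for every $\theta>0$. We apply this on each face to the multilinear interpolation of $(\phi(n\,\cdot)-\phi(0))/n$. It follows that $n^{-1}\max_{S_n}|\phi-\phi(0)|\to0$ in probability. (For this use of Sobolev inequalities on spheres, compare \cite{BeS}.)

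Fix $\delta\in(0,1]$, and let $n=\lceil(1+\delta)L\rceil$ and $w=d_\kappa(\cdot,\Lambda_{L+1})$. By \eqref{e:fpp}, with probability tending to one we have $|\phi-\phi(0)|\le w$ on $S_n$. In that case the function that equals $\med(\phi(0)-w,\phi,\phi(0)+w)$ on $\Lambda_n$ and $\phi$ elsewhere is $\kappa$-Lipschitz. So the $\F^{\Lambda_n}$-measurable event
\[
\mathcal A_{L,\delta}=\{\text{some $\kappa$-Lipschitz function equals $\phi$ off $\Lambda_n$ and is constant on }\Lambda_{L+1}\}
\]
has probability tending to one as $L\to\infty$.

\medskip
\textbf{Step 2: Comparison with zero boundary values.}
Let $\Lambda=\Lambda_L$. Let $K^0_\Lambda$ be the polytope with the same $\kappa$ and zero boundary values, and let $X_L=\log(|K_\Lambda^0|/|K_\Lambda|)$. Since $K^0_\Lambda\supset\frac12(K_\Lambda-K_\Lambda)$, we have $X_L\ge0$.

Given $\F^{\Lambda_n}$, the heights on $\Lambda_n\setminus\Lambda$ have a log-concave density, which is proportional to $|K_\Lambda|$ on the allowed configurations. On $\mathcal A_{L,\delta}$, some allowed configuration $y$ has $|K_\Lambda|=|K^0_\Lambda|$. Lemma~\ref{l:entropy} therefore gives $\E(X_L\mid\F^{\Lambda_n})\le|\Lambda_n\setminus\Lambda|$ on this event. As $\delta$ is arbitrary, Markov's inequality yields
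\begin{equation}\label{e:volume}
X_L/|\Lambda_L|\to0\quad\text{in probability.}
\end{equation}

\medskip
\textbf{Step 3: A strict inequality in a fixed box.}
Let $B=\Lambda_R$ contain $H$, with $R$ even. A \emph{datum} $a$ consists of values of $\kappa$ on the bonds touching $B$ and of heights on $\partial B$ modulo constants, such that the associated polytope $K(a)\subset\R^B$ has positive volume. Negatives and averages of data with the same $\kappa$ are formed on the heights only. The average $\bar G(a)$ of $G$ over $K(a)$ is continuous and odd in $a$. Call $a$ \emph{balanced} if, for every $b\in H$, the range of $\eta_b$ over $K(a)$ is a symmetric interval.

We claim that the datum of $\omega$ is balanced with probability tending to one as $R\to\infty$. Let $b=(x,y)\in H$. The range of $\eta_b$ is contained in $[-d_\kappa(x,y),d_\kappa(x,y)]$. On $\mathcal A_{R/2,1}$ take a function $\tilde\phi$ as in the definition of that event, and let $w=d_\kappa(\cdot,\Lambda_{R/2}^c)$. The functions $\tilde\phi\pm\min(w,d_\kappa(x,\cdot))$ are $\kappa$-Lipschitz and equal $\phi$ off $B$. They attain the two endpoints as soon as $w(y)\ge d_\kappa(x,y)$. So the claim follows from \eqref{e:fpp}.

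Fix $\theta>0$. Choose $R$ and a compact set $\mathcal K=-\mathcal K$ of balanced data that has probability at least $1-\theta$. For data $a,a'$ with the same $\kappa$, define
\[
\Delta(a,a')=\log\big|K\big(\tfrac{a+a'}2\big)\big|-\tfrac12\log|K(a)|-\tfrac12\log|K(a')|.
\]
This function is continuous, and it is non-negative by Brunn--Minkowski. If it vanishes, then $K(a')=K(a)+v$ for some $v\in\R^B$. If both data are also balanced, then $\nabla_bv=0$ for $b\in H$, and so $\bar G(a)=\bar G(a')$. By compactness there is $c_*>0$ such that
\begin{equation}\label{e:strict}
\Delta(a,a')\ge c_*\big(|\bar G(a)-\bar G(a')|-\theta\big)\qquad\text{for all }a,a'\in\mathcal K\text{ with the same }\kappa.
\end{equation}

\medskip
\textbf{Step 4: Conclusion.}
Let $B_j=z_j+B$, $1\le j\le k$, be the translates with $z_j\in(2R+2)\Z^d$ that lie in $\Lambda=\Lambda_L$. Then $k$ is of order $|\Lambda|$. Let $a_j$ be the datum of $B_j$, and let $S=\Lambda\setminus\bigcup_jB_j$. Let $\sigma_j$ be the sign of $\E(G\circ\tau_{z_j}\mid\F^\Lambda)$, and set
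\[
Y=\sum_{j=1}^k\big(\sigma_j\bar G(a_j)-2\cdot\1\{a_j\notin\mathcal K\}\big)\le k.
\]
Since $\Tail\subset\F^\Lambda\subset\F^{B_j}$, Jensen's inequality and stationarity give
\begin{equation}\label{e:Ylower}
\E Y\ge k\big(\E|\E(G\mid\Tail)|-2\theta\big).
\end{equation}

Condition on $\F^\Lambda$, and regard $Y$ as a function of the heights $\chi\in\R^S$. Let $w(\chi)$ and $w^0(\chi)$ be the volumes of the sections of $K_\Lambda$ and $K_\Lambda^0$ at $\chi$. Each is a product of the volumes in the boxes $B_j$, times the indicator of the remaining constraints. If $w(\chi),w(\chi')>0$, then \eqref{e:strict}, applied to the pairs $(a_j,-a_j')$, gives
\[
w^0\Big(\frac{\chi-\chi'}2\Big)=\sqrt{w(\chi)w(\chi')}\,\e^{\sum_j\Delta(a_j,-a'_j)}\ge\sqrt{w(\chi)w(\chi')}\,\e^{c_*(Y(\chi)+Y(\chi')-\theta k)}.
\]
By Pr\'ekopa--Leindler, $|K^0_\Lambda|\ge\e^{-c_*\theta k}\int w\,\e^{2c_*Y}$. By Jensen's inequality, $X_L\ge2c_*\E(Y\mid\F^\Lambda)-c_*\theta k$. Together with \eqref{e:volume} and $Y\le k$, this shows that $\limsup_L\E Y/k\le\theta/2$. Now \eqref{e:Ylower} gives $\E|\E(G\mid\Tail)|\le3\theta$, and $\theta$ was arbitrary.
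\end{proof}

\section{Bounds on local densities}\label{s:local}

The endpoints of a bond $b$ are joined by $2d$ internally disjoint paths of length at most $9$. For $b=(0,e_1)$, take $b$ itself, the $2d-2$ paths of length three, and the path that runs straight between the successive points $0,-e_1,-e_1+2e_2,2e_1+2e_2,2e_1,e_1$. Let $\Theta_b$ be the union of these paths, and let $\ell_b$ be the smallest of their $\kappa$-lengths. Every $\kappa$-Lipschitz function satisfies $|\nabla_b\psi|\le\ell_b$.

\begin{definition}
A hammock model is \emph{dominated} if for each finite connected bond set $H$ there is a finite measure $\nu_H$ on the values of $(\eta_b,\kappa_b)_{b\in H}$, covariant under shifts, such that:
\begin{itemize}
\item[(D1)] if $H_1,\dots,H_m$ are vertex-disjoint, the joint law on their union is at most $\nu_{H_1}\otimes\dots\otimes\nu_{H_m}$;
\item[(D2)] $\nu_T(s_b<t\ \forall b\in A)\le C^{|T|}t^{|A|}$ for all trees $T$, all $A\subset T$ and all $t\in(0,1]$;
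\item[(D3)] $\nu_{\Theta_b}(\ell_b>t)\le Ct^{1-2d}$ for all $t>0$.
\end{itemize}
On $\T_N$, (D1) is required only for bond sets inside a translate of $\Lambda_{N/4}$, and the $\nu_H$ must not depend on $N$.
\end{definition}

In a dominated model (with $N$ large, on the torus), $\E\ell_b^{5/2}\le C$, because $2d-1\ge3$. The union bound used for \eqref{e:fpp} shows that there is $c_0>0$ with
\begin{equation}\label{e:slackpaths}
\sum_\gamma\nu_\gamma\Big(\sum_{b\in\gamma}s_b<c_0n\Big)\le\e^{-n},
\end{equation}
where $\gamma$ runs over the self-avoiding paths with $n$ bonds from a given vertex.

\subsection{Monotone potentials}

If $T$ is a spanning forest of a finite bond set $H$, then $\eta_T$ determines $\eta_H$. The Lebesgue measure $\d\eta_T$ does not depend on the choice of $T$.

\begin{lemma}\label{l:domA}
Suppose that the extension in (A) is centred. Then, for every finite $H$, the law of $(\eta_b,\kappa_b)_{b\in H}$ is at most
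\[
\nu_H=C^{|T|}\,\1\{|\eta_b|\le\kappa_b\ \forall b\in H\}\,\d\eta_T\prod_{b\in H}\rho(\d\kappa_b),
\]
where $C=C(d,V)$. With these measures the extension is dominated.
\end{lemma}

\begin{proof}
\textbf{Step 1: The density at zero.}
Let $\mathcal B_T=\{|\eta_b|\le\delta\ \forall b\in T\}$. We show that $\P(\mathcal B_T)\le(C\delta)^{|T|}$. Let $\gamma=1/(8d)$, and choose $r>0$ with $\rho((0,r))\le\gamma$.

Given $\Tail$ and $\mathcal B_T$, each $\eta_b$ has a symmetric log-concave law on $[-\kappa_b,\kappa_b]$. Such a law is unimodal, so $\P(s_b<\gamma\kappa_b\mid\mathcal B_T)\le\gamma$. By \eqref{e:rho}, also $\P(\kappa_b<r\mid\mathcal B_T)\le\gamma$.

Let $x$ be a leaf of $T$, and let $T'$ be $T$ without the bond at $x$. Given $\mathcal B_T$, with probability at least $1/2$ all $2d$ bonds at $x$ have slack at least $\gamma r$. Then the interval $K_{\{x\}}$ has length at least $2\gamma r$. This length and the event $\mathcal B_{T'}$ are $\F^{\{x\}}$-measurable. Hence
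\[
\tfrac12\P(\mathcal B_T)\le\P\big(\mathcal B_T,\ |K_{\{x\}}|\ge2\gamma r\big)\le\frac{\delta}{\gamma r}\P(\mathcal B_{T'}),
\]
and the claim follows by induction.

\medskip
\textbf{Step 2: The density elsewhere.}
A symmetric log-concave measure gives a centred cube at least as much mass as any of its translates. Apply this given $\Tail$, and then use \eqref{e:rho}. For $y\in\R^T$ and Borel $A\subset(0,\infty)^H$ we obtain
\[
\P\big(\eta_T\in y+[-\delta,\delta]^T,\ \kappa_H\in A\big)\le\P(\mathcal B_T,\ \kappa_H\in A)\le\frac{(C\delta)^{|T|}\rho^{\otimes H}(A)}{\rho((|T|\delta,\infty))^{|H|}}.
\]
Letting $\delta\to0$ proves the bound by $\nu_H$, since the constraints $|\eta_b|\le\kappa_b$ hold almost surely.

\medskip
\textbf{Step 3: Domination.}
The measures $\nu_H$ are multiplicative over components, which gives (D1). On a tree, each bond carries mass $C\int\e^{-V}$, of which at most $2Ct$ lies on $\{s_b<t\}$. This gives (D2) and the finiteness of $\nu_H$. If $\ell_b>t$, then each of the $2d$ paths has a bond with $\kappa>t/9$. Removing one such bond from all paths but one leaves a spanning tree of $\Theta_b$. Therefore $\nu_{\Theta_b}(\ell_b>t)\le C\rho((t/9,\infty))^{2d-1}\le Ct^{1-2d}$.
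\end{proof}

\subsection{Convex potentials with tilt}

In this subsection $V$ is monotone and convex, so $V(s)\ge c|s|-C$, and $u$ is admissible.

\begin{lemma}\label{l:torusdensity}
There are $c,C>0$, depending only on $d,V,u$, such that $\xi\sim\mu_{N,u}$ has the following property. For every bond set $H$ with spanning forest $T$,
\begin{equation}\label{e:convexdensity}
\text{the density of $\xi_T$ is at most }\prod_{b\in H}C\e^{-cV(\xi_b)}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: Entropy.}
Write $\xi=u+\nabla\phi$ with $\phi(0)=0$, and let $\mathcal H=\sum_bV(\xi_b)$. Lemma~\ref{l:entropy} with $y=0$ gives $\E\mathcal H\le CN^d$. By stationarity $\E|\xi_b|\le C$, and hence $\ent(\xi_b)\le C_1$ for some $C_1>0$. Restricting the partition function $Z$ to small $\|\phi\|_\infty$ gives $\ent(\phi)=\log Z+\E\mathcal H\ge-CN^d$.

Order $\{0,\dots,N-1\}^d$ lexicographically. Let $\iota_0=0$, and $\iota_x=C_1-\ent(\phi(x)\mid\phi(y),\,y<x)$ for $x\ne0$. Each $x\neq0$ has an earlier neighbour, so $\iota_x\ge0$. By the chain rule, $\sum_x\iota_x\le CN^d$.

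Root each component of $T$ at its first vertex. Then $\xi_T$ is a volume-preserving affine image of the heights relative to the roots. Since conditioning reduces entropy, the chain rule gives $\ent(\xi_T)\ge-\sum_x\iota_x$, where the sum is over the vertices of $T$. Averaging over all translates of $T$ yields $\ent(\xi_T)\ge-C|T|$.

\medskip
\textbf{Step 2: The density.}
The density of $\xi_T$ is $\prod_{b\in H}\e^{-V(\xi_b)}$ times a log-concave function. By Lemma~\ref{l:entropy}, its value at $y$ is at most $C^{|T|}\exp(-\sum_{b\in H}\E B_V(y_b,\xi_b))$. In particular each $\xi_b$ has a uniformly bounded density. It remains to show that $\E B_V(s,\xi_b)\ge cV(s)-C$ when $V(s)<\infty$. Recall that $B_V\ge0$.

Suppose that $\{V<\infty\}$ is bounded. Then $\xi_b$ lies in a fixed compact subset of its interior with probability at least $1/2$. For $a$ in that subset, $B_V(s,a)\ge V(s)-C$, as required.

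Otherwise $V$ is finite everywhere. With probability at least $1/2$, the $2d$ gradients at an endpoint $x$ of $b$ are bounded by some $C_2$. For such heights off $x$, the conditional density of $\xi_b$ on $[-1,1]$ is at least $\e^{-2dV(2C_2+1)}/\int\e^{-V}$. So $\xi_b$ lies in each of $[-1,0]$ and $[0,1]$ with probability at least $c$. If $|a|\le1$ and $as\le0$, then $B_V(s,a)\ge V(s)-V(1)$. This completes the proof.
\end{proof}

\begin{lemma}\label{l:domB}
Suppose that $\mu$ satisfies \eqref{e:convexdensity} for all finite $H$. Then the extension of $(\mu,\mu')$ in (B) satisfies (F2) for every $\mu'$, and the extension of $(\mu,\mu)$ is dominated.
\end{lemma}

\begin{proof}
For $V(a)<\infty$ let $w_t(a)=V(|a|+t)-V((|a|-t)_+)$. Since $\min(1,y)\le C(1-\e^{-cy})$,
\begin{equation}\label{e:modulus}
\int\min(1,w_t)\,\e^{-cV}\le C\int\big(\e^{-cV((|a|-t)_+)}-\e^{-cV(|a|+t)}\big)\,\d a\le Ct.
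\end{equation}
If $\kappa_b<t$, then $|\eta_b|<t$ and $Z_b<U_b(t)-U_b(\eta_b)\le2w_t(\xi_b)$. By \eqref{e:convexdensity} and \eqref{e:modulus}, this happens on all bonds of a forest $A$ with probability at most $(Ct)^{|A|}$. This is (F2).

If $\mu'=\mu$, let $\nu_H$ be the image of the measure
\[
\prod_{b\in H}C^2\e^{-cV(\xi_b)-cV(\xi'_b)-Z_b}\ \d\xi_T\,\d\xi'_T\,\d Z_H,\qquad Z_H\in(0,\infty)^H,
\]
under the map that defines $(\eta,\kappa)$. Then (D1) holds. If $s_b<t$, then $Z_b<w_t(\xi_b)+w_t(\xi'_b)$, so (D2) follows from \eqref{e:modulus}. Finally, $U_b(t)\ge2V(t/2)\ge c|t|-C$. Hence $\ell_b\le\kappa_b\le C(1+V(\xi_b)+V(\xi_b')+Z_b)$, which has an exponential tail under $\nu_{\Theta_b}$. This gives (D3).
\end{proof}

\section{Tangent fields and the representation of variances}\label{s:tangent}

\subsection{Tangent fields on a polytope}

Let $K\subset\R^k$ be a bounded convex polytope of positive volume, and let $\langle\cdot\rangle$ denote the average over $K$. We write $D$ for derivatives in configuration space and $|\cdot|$ for Euclidean or Hilbert--Schmidt norms. A field $v\in H^1(K;\R^k)$ is \emph{tangent} if its normal trace vanishes on every facet. In that case $\langle v\cdot DG\rangle=-\langle G\dv v\rangle$ for Lipschitz $G$.

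\begin{lemma}\label{l:polytope}
\begin{itemize}
\item[(a)] Every tangent field satisfies $\langle(\dv v)^2\rangle=\langle\tr(Dv\,Dv)\rangle\le\langle|Dv|^2\rangle$.
\item[(b)] Every tangent field satisfies $\langle|v|^2\rangle\le4\diam(K)^2\langle|Dv|^2\rangle$.
\item[(c)] For every affine $F$ there is a tangent field with $\langle v\cdot DF\rangle=\langle|Dv|^2\rangle=\langle(F-\langle F\rangle)^2\rangle$.
\end{itemize}
\end{lemma}

\begin{proof}
Smooth tangent fields that vanish near the faces of codimension at least two are dense among tangent fields. To see this, first replace $v$ by the bounded field $v\min(1,n/|v|)$. Then multiply by logarithmic cut-offs around those faces, which have zero $H^1$-capacity. Finally use a partition of unity. Near a facet, extend the normal component oddly and the other components evenly, and mollify.

It therefore suffices to prove (a) and (b) for such fields. We have
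\[
(\dv v)^2-\tr(Dv\,Dv)=\dv\big(v\dv v-(v\cdot D)v\big).
\]
The field in brackets is tangent, because the facets are flat. This proves (a). For $y_0\in K$, integrating the divergence of $(v\cdot(y-y_0))v$ gives
\[
\langle|v|^2\rangle=-\big\langle(y-y_0)\cdot(v\dv v+(v\cdot D)v)\big\rangle.
\]
So (b) follows from (a) and the Cauchy--Schwarz inequality.

For (c), solve $-\Delta w=F-\langle F\rangle$ with Neumann boundary conditions. On a bounded convex domain, a weak solution of the Neumann problem with $L^2$ right-hand side lies in $H^2$ \cite[Theorem 3.2.1.3]{Grisvard}. So $v=Dw$ is tangent. Since $Dv$ is symmetric, equality holds throughout (a), and (c) follows.
\end{proof}

The field in (c) depends measurably on the parameters of $K$, since it is the limit of polynomial Galerkin approximations.

Now consider a hammock model. Almost surely, each facet of $K_\Lambda$ lies in a hyperplane $\{\eta_b=\pm\kappa_b\}$ for exactly one bond $b$. Indeed, two bonds can give the same hyperplane only if they join one vertex of $\Lambda$ to two outside vertices whose height difference takes one of finitely many $\kappa$-dependent values. We say that $b$ \emph{owns} the facet.

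A random variable restricts to a function on $K_\Lambda$ once $\F^\Lambda$ is fixed. We write $\partial_y$ for its weak derivative in $\phi(y)$, and set $D_\Lambda=(\partial_y)_{y\in\Lambda}$ and $D=(\partial_y)_y$.

\begin{definition}
A random gradient field $g=g(\omega)$ is \emph{tangent in $\Lambda$} if the following holds almost surely. For every $b$ touching $\Lambda$, the restriction of $g_b$ to $K_\Lambda$ lies in $H^1$ and has zero trace on the facets owned by $b$.
\end{definition}

For $A\subset\Lambda$, the polytopes $K_A$ are slices of $K_\Lambda$. So by Fubini's theorem tangency in $\Lambda$ implies tangency in $A$. A random vector $v=(v_x)_{x\in\Lambda}$, extended by zero, is a tangent field on $K_\Lambda$ exactly when $\nabla v$ is tangent in $\Lambda$. We have $\diam K_\Lambda\le2|\Lambda|^{1/2}\sum_{b\text{ touches }\Lambda}\ell_b$. In a dominated model, Lemma~\ref{l:polytope}(b) and H\"older's inequality thus give, for such $v$,
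\begin{equation}\label{e:crude}
\|v\|_{L^{10/9}(\P)}\le2\|\diam K_\Lambda\|_{L^{5/2}(\P)}\|D_\Lambda v\|_{L^2(\P)}\le C|\Lambda|^{3/2}\|D_\Lambda v\|_{L^2(\P)}.
\end{equation}
These remarks also apply to $\Lambda=\T_N$. There $\partial_y$ is the derivative along $\1_y-N^{-d}$, and $\sum_y(\partial_yG)^2$ is the squared norm of the gradient of $G$ within the hyperplane.

\subsection{Coercivity}

From now on $\|\cdot\|_*$ denotes the norm of $L^{20/19}(\P)$, and $|b-b'|$ the distance between two bonds.

\begin{proposition}\label{p:coercive}
Consider a dominated hammock model, a bond $b=(x,x+e_i)$ and the box $\Lambda=x+\Lambda_L$. On the torus assume $L\le N/4$. There is an event $\mathcal G$ with $\P(\mathcal G^c)\le C\e^{-cL}$ such that every $g$ that is tangent in $\Lambda$ satisfies
\[
\|g_b\1_{\mathcal G}\|_*^2\le C\sum_{b'\subset\Lambda}\e^{-c|b-b'|}\,\E|D_\Lambda g_{b'}|^2.
\]
The constants depend only on $d$ and the measures $\nu_H$.
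\end{proposition}

\begin{proof}
We may assume that $x=0$. We may also assume that $L$ is large, since otherwise $\mathcal G=\emptyset$ will do.

\medskip
\textbf{Step 1: Good blocks.}
For even $R\ge4$ and $z\in\Z^d$, consider the lattice boxes $Q_z=Rz+[0,R]^d$ and $Q_z^*=Rz+[-R,2R]^d$. We use only those $z$ with $Q_z^*\subset\Lambda_{L-1}$.

Let $\Gamma_z$ be the least constant such that $\langle G^2\rangle\le\Gamma_z\langle|DG|^2\rangle$ for all $G\in H^1(K_{Q_z^*})$ that vanish on some facet. It is finite by Friedrichs' inequality. We set $\Gamma_z=0$ if the polytope has volume zero. Call $z$ \emph{good} if
\begin{itemize}
\item[(i)] $\ell_{b'}\le c_0R/4$ for all $b'\subset Q_z$;
\item[(ii)] every self-avoiding path with $R/2$ bonds that starts in $Q_z$ has total slack at least $c_0R/2$;
\item[(iii)] $\Gamma_z\le\Gamma$.
\end{itemize}
The event that $z$ is bad is a union of events, each depending on a connected set of bonds that touch $Q_z^*$. By (D3) and \eqref{e:slackpaths}, the $\nu$-masses of those violating (i) or (ii) sum to at most $CR^d(R^{1-2d}+\e^{-R/2})$. For fixed $R$, the mass of $\{\Gamma_z>\Gamma\}$ tends to zero as $\Gamma\to\infty$. Given $\theta\in(0,1)$, we can therefore choose $R$ and then $\Gamma$ so that the total is at most $\theta$. The bond sets for distinct $z$ in one residue class modulo $4$ are vertex-disjoint. So (D1) gives
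\begin{equation}\label{e:peierls}
\P(\text{all $z\in S$ are bad})\le\theta^{|S|/4^d}.
\end{equation}

\medskip
\textbf{Step 2: The estimate in a good block.}
Let $z$ be good and $b'=(x',y')\subset Q_z$. Let $\phi^*$ maximise $\eta_{b'}$ over $K_{Q_z^*}$, and extend it by $\phi$. Put $t=\nabla_{b'}(\phi^*-\phi)\in[0,2\ell_{b'}]$ and $w=(t-d_s(\cdot,y'))_+$. The functions $\phi\pm w$ are $\kappa$-Lipschitz. Hence so is
\[
\phi'=\med\big(\phi-w,\ \phi^*-\phi^*(x')+\phi(x'),\ \phi+w\big).
\]
We have $\nabla_{b'}\phi'=\nabla_{b'}\phi^*$. By (i) and (ii), $\phi'=\phi$ at graph distance at least $R/2$ from $y'$. Thus $\phi'$ is a maximiser at which every bond leaving $Q_z^*$ has positive slack.

The linear functional $\eta_{b'}$ lies in the span of the normals of the facets through this maximiser. These facets are owned by bonds inside $Q_z^*$. It follows that $x'$ and $y'$ are joined by a path of such bonds: otherwise the indicator of the component of $x'$ would be orthogonal to all these normals, but not to $\eta_{b'}$. Since $g$ is a gradient field,
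\[
|g_{b'}|\1\{z\text{ good}\}\le\sum_{b''\subset Q_z^*}|g_{b''}|\,\1\{\Gamma_z\le\Gamma,\ b''\text{ owns a facet of }K_{Q_z^*}\}.
\]
The indicators on the right are $\F^{Q_z^*}$-measurable. Tangency and the definition of $\Gamma_z$ now give
\begin{equation}\label{e:good}
\E\big(g_{b'}^2\1\{z\text{ good}\}\big)\le C\sum_{b''\subset Q_z^*}\E|D_\Lambda g_{b''}|^2.
\end{equation}

\medskip
\textbf{Step 3: A maximum principle in the holes.}
Call two sites $*$-adjacent if their $\ell^\infty$-distance is one. Let $\mathcal C$ be the $*$-connected component of $0$ in the union of $\{0\}$ and the bad sites. Fix a $*$-connected set $S\ni0$ with $k$ elements. Let $\partial^*S$ consist of the sites outside $S$ that are $*$-adjacent to $S$ and are joined to infinity by a nearest-neighbour path avoiding $S$. This set is connected \cite[Lemma 2.23]{Kesten}; see also \cite{Timar}.

Let $U=\bigcup_{z\in\partial^*S}Q_z$, and let $A$ be the union of the finite components of $\Z^d\setminus U$. Then $\partial A\subset U$. The blocks met by an infinite self-avoiding path from $Q_0$ form an infinite connected set containing $0$, so they include a block of $\partial^*S$. Hence both endpoints of $b$ lie in $A\cup U$.

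The set $A$ and the boxes $Q_z^*$, $z\in\partial^*S$, lie in $\Lambda_{C_1k}$ for some $C_1$. We assume $C_1k\le L-1$ and put
\[
\mathcal D_k=\sum_{b'\subset\Lambda_{C_1k}}\E|D_\Lambda g_{b'}|^2.
\]
Write $g=\nabla v$, and define
\[
v^+=\big(v-\max_Uv\big)_+\1_A,\qquad v^-=\big(\min_Uv-v\big)_+\1_A.
\]
These are Lipschitz functions of $(g_{b'})_{b'\subset\Lambda_{C_1k}}$, and $\E|D_Av^\pm|^2\le Ck^C\mathcal D_k$. They are tangent fields on $K_A$. Indeed, on a facet owned by $b'$, the function $v$ takes the same value at both endpoints of $b'$. The same then holds for $v^\pm$, and if one endpoint is in $U$ this common value is zero. By \eqref{e:crude}, $\|v^\pm\|_{L^{10/9}}\le Ck^C\mathcal D_k^{1/2}$.

On $\{\mathcal C=S\}$ all sites of $\partial^*S$ are good. Since $\partial^*S$ is connected, on this event
\[
|g_b|\le|v^+|+|v^-|+\max_Uv-\min_Uv\le|v^+|+|v^-|+\sum_{z\in\partial^*S}\ \sum_{b'\subset Q_z}|g_{b'}|\1\{z\text{ good}\}.
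\]
By \eqref{e:good} and H\"older's inequality,
\begin{equation}\label{e:oneS}
\|g_b\1\{\mathcal C=S\}\|_*\le Ck^C\,\P(\mathcal C=S)^{1/20}\,\mathcal D_k^{1/2}.
\end{equation}

\medskip
\textbf{Step 4: Summation.}
There are at most $C_d^k$ sets $S$ of size $k$, where $C_d$ depends only on $d$. By \eqref{e:peierls}, $\P(\mathcal C=S)\le\theta^{(k-1)/4^d}$. Choose $\theta$ with $C_d\theta^{1/(20\cdot4^d)}\le\e^{-2}$, and let $\mathcal G=\{C_1|\mathcal C|\le L-1\}$. Then $\P(\mathcal G^c)\le C\e^{-cL}$. Summing \eqref{e:oneS} gives $\|g_b\1_{\mathcal G}\|_*\le C\sum_{k\le(L-1)/C_1}\e^{-k}\mathcal D_k^{1/2}$. The proposition follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Passage to infinite volume}

\begin{definition}
A \emph{tangent pair} $(g,M)$ on $\Z^d$ consists of a random gradient field $g$ that is tangent in every box, and of $M_x=(M_{x,y})_y\in L^2(\P;\ell^2(\Z^d))$, $x\in\Z^d$, such that $Dg_{(x,x')}=M_{x'}-M_x$ for all bonds.
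\end{definition}

One should think of $g=\nabla v$ and $M_x=Dv_x$, although $v$ itself need not be defined. In a dominated model, letting $L\to\infty$ in Proposition~\ref{p:coercive} gives
\begin{equation}\label{e:coercive}
\|g_b\|_*^2\le C\sum_x\e^{-c|x-b|}\,\E|M_x|^2.
\end{equation}
We say that $(g^n,M^n)\rightharpoonup(g,M)$ if every $g^n_b$ converges weakly in $L^{20/19}$ and every $M^n_x$ converges weakly in $L^2(\P;\ell^2)$. By reflexivity, a sequence that is bounded in each of these coordinates has a subsequence that converges in this sense.

\begin{lemma}\label{l:closed}
Suppose that $(g^n,M^n)\rightharpoonup(g,M)$. Suppose also that, for every box $\Lambda$ and all large $n$, $g^n$ is tangent in $\Lambda$ and $\partial_yg^n_{(x,x')}=M^n_{x',y}-M^n_{x,y}$ for $y\in\Lambda$. Then $(g,M)$ is a tangent pair.
\end{lemma}

\begin{proof}
The hypotheses are linear. By Mazur's lemma and a diagonal argument, we may therefore assume strong convergence in each coordinate. Fix $\Lambda$. Along a subsequence, almost surely $g^n_b$ converges in $L^1(K_\Lambda)$ and $D_\Lambda g^n_b$ converges in $L^2(K_\Lambda)$. So $g^n_b$ converges in $H^1(K_\Lambda)$, and traces pass to the limit.
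\end{proof}

\begin{proposition}\label{p:representation}
Consider a centred dominated hammock model on $\Z^d$, or on $\T_N$ with $N$ large. Let $F=\sum_bf_b\eta_b$ be a finite sum. Then $\E F^2\le C\sum_bf_b^2$, where $C$ depends only on $d$ and the $\nu_H$. On $\Z^d$ there is a tangent pair with
\begin{equation}\label{e:representation}
\sum_bf_b\,\E g_b=\E F^2\ge\sum_x\E|M_x|^2.
\end{equation}
\end{proposition}

\begin{proof}
We have $F\in L^2$ because $|\eta_b|\le\ell_b$, and $\E(F\mid\Tail)=0$.

On $\Z^d$, let $v^L$ be the field of Lemma~\ref{l:polytope}(c) on $K_{\Lambda_L}$, extended by zero. Let $g^L=\nabla v^L$ and $M^L_x=D_{\Lambda_L}v^L_x$. By backward martingale convergence,
\[
\sum_bf_b\,\E g_b^L=\sum_x\E|M^L_x|^2=\E\Var(F\mid\F^{\Lambda_L})\uparrow\E F^2.
\]
For fixed $b$, apply Proposition~\ref{p:coercive} in the box of radius $\lfloor L/2\rfloor$ around $b$. By \eqref{e:crude} and H\"older's inequality, $\|g^L_b\1_{\mathcal G^c}\|_*\le CL^C\e^{-cL}\|F\|_{L^2}$. Hence $\|g^L_b\|_*$ is bounded in $L$. By Lemma~\ref{l:closed}, a subsequential limit is a tangent pair, and it satisfies \eqref{e:representation}. By \eqref{e:coercive}, $\sum_b(\E g_b)^2\le C\E F^2$. The Cauchy--Schwarz inequality in \eqref{e:representation} now gives the variance bound.

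On the torus, take the field $v$ of Lemma~\ref{l:polytope}(c) on $K_{\T_N}$, and let $g=\nabla v$. Then $\sum_bf_b\E g_b=\E|Dv|^2=\E F^2$. Proposition~\ref{p:coercive} with $L=\lfloor N/4\rfloor$ and \eqref{e:crude} give $\sum_b(\E g_b)^2\le C(1+N^C\e^{-cN})\E F^2$. We conclude in the same way.
\end{proof}

\section{Scaling limit of hammock models}\label{s:scaling}

Throughout this section, $\P$ is an ergodic, centred and dominated hammock model on $\Z^d$, and $F_\eps$ is given by \eqref{e:observable} with $u=0$.

\subsection{The homogenised matrix}

A tangent pair is \emph{stationary} if $g_{b+z}=g_b\circ\tau_z$ and $M_{x+z,y+z}=M_{x,y}\circ\tau_z$. Its \emph{slope} is the vector $(\E g_{(0,e_i)})_{i\le d}$. Non-zero constant fields are not tangent, so we must first show that every slope occurs. We do so by moving nearly saturated clusters together, in the spirit of \cite{Richthammer,MilP}.

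\begin{lemma}\label{l:coordinates}
There is a random map $\Psi^0\colon\Z^d\to\R^d$ with $|\Psi^0(x)-x|\le2$ such that, for each $j$, $(\nabla\Psi^0_j,D\Psi^0_j)$ is a stationary tangent pair with slope $e_j$.
\end{lemma}

\begin{proof}
Let $\mathcal C_t(x)$ be the cluster of $x$ formed by the bonds with $s_b<t$, and let $m_t(x)$ be its barycentre. Define
\[
r(x)=\min\Big(1,\ \min_T\max_{b\in T}s_b\Big),\qquad\Psi^0(x)=\frac1{r(x)}\int_0^{r(x)}m_t(x)\,\d t,
\]
where $T$ runs over the trees with three bonds that contain $x$. For $t\le r(x)$ the cluster has at most three vertices. So $\Psi^0(x)-x$ is a stationary local function bounded by $2$.

Suppose that the slacks change by at most $\delta$. Then so does $r(x)$, and below both values of $r(x)$ the cluster $\mathcal C_t(x)$ changes only for $t$ in a set of measure $C\delta$. Hence $\Psi^0(x)$ is locally Lipschitz on $\{r(x)>0\}$, with $|D\Psi^0(x)|\le C/r(x)$. By (D2), $\P(r(x)<t)\le Ct^3$. Thus $\E|D\Psi^0(x)|^2<\infty$, and $\Psi^0(x)\in H^1(K_\Lambda)$ almost surely.

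In the relative interior of a facet owned by $(x,y)$, this bond is the only one with zero slack. There $\mathcal C_t(x)=\mathcal C_t(y)$ for all $t>0$. Since $r(x)=\sup\{t\le1:|\mathcal C_t(x)|\le3\}$, we get $r(x)=r(y)>0$ and $\Psi^0(x)=\Psi^0(y)$. This proves tangency.
\end{proof}

By \eqref{e:coercive} and Lemma~\ref{l:closed}, the stationary tangent pairs form a Hilbert space with squared norm $\E|M_0|^2$. The slope is a bounded linear map on this space, and it is onto by Lemma~\ref{l:coordinates}. Therefore
\begin{equation}\label{e:q}
\mathsf p\cdot q\mathsf p=\min\big\{\E|M_0|^2:(g,M)\text{ is a stationary tangent pair with slope }\mathsf p\big\}
\end{equation}
defines a symmetric positive-definite matrix $q$, and the minimiser depends linearly on $\mathsf p\in\R^d$.

\subsection{Convergence to the Gaussian free field}

\begin{theorem}\label{t:hammock}
With $q$ as in \eqref{e:q}, $F_\eps$ converges in law to $\mathcal N(0,\Qf)$ and $\E F_\eps^2\to\Qf$.
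\end{theorem}

\begin{proof}
\textbf{Step 1: Upper bound for the variance.}
Let $(g^\eps,M^\eps)$ be the pair that Proposition~\ref{p:representation} associates with $F_\eps$. The quantities $\E F_\eps^2$, $\sum_x\E|M_x^\eps|^2$ and $\sum_b\|g_b^\eps\|_*^2$ are bounded for $\eps\le1$. Set
\[
w_i^\eps(y)=\eps^{-d/2}\,\E g^\eps_{(x,x+e_i)},\qquad x=\lfloor y/\eps\rfloor.
\]
Then $w^\eps$ is bounded in $L^2(\R^d;\R^d)$. Pass to a sequence along which $\E F_\eps^2$ tends to its upper limit $\Sigma$ and $w^\eps$ converges weakly to some $w$. Then $\Sigma=\int f\cdot w$. As a limit of discrete gradients, $w$ is curl-free. So it lies in the $L^2$-closure of $\nabla C_c^\infty(\R^d)$.

Let $\Pi\subset\R^d$ be a half-open cube and $\Pi_\eps=\{z\in\Z^d:\eps z\in\Pi\}$. The averages
\[
\bar g^\eps_b=\frac{\eps^{-d/2}}{|\Pi_\eps|}\sum_{z\in\Pi_\eps}g^\eps_{b+z}\circ\tau_{-z},\qquad
\bar M^\eps_{x,y}=\frac{\eps^{-d/2}}{|\Pi_\eps|}\sum_{z\in\Pi_\eps}M^\eps_{x+z,y+z}\circ\tau_{-z}
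\]
form tangent pairs. By Cauchy--Schwarz, they are bounded in each coordinate. The difference $\bar g^\eps_{b+e_i}-\bar g^\eps_b\circ\tau_{e_i}$ involves only $O(\eps^{1-d})$ terms, so its norm is $O(\eps^{1/2})$. The same holds for $\bar M^\eps$. Any subsequential limit is therefore a stationary tangent pair. Its slope is the average $w_\Pi$ of $w$ over $\Pi$. By \eqref{e:q}, weak lower semicontinuity and Cauchy--Schwarz,
\[
|\Pi|\,w_\Pi\cdot qw_\Pi\le\liminf_{\eps\to0}\sum_{z\in\Pi_\eps}\E|M_z^\eps|^2.
\]
Sum over a partition of $\R^d$ into cubes, and let its mesh tend to zero. By \eqref{e:representation} we get $\int w\cdot qw\le\Sigma$. Hence
\begin{equation}\label{e:upper}
\limsup_{\eps\to0}\E F_\eps^2=\Sigma\le\int(2f\cdot w-w\cdot qw)\le\Qf.
\end{equation}

\medskip
\textbf{Step 2: A nearly optimal tangent field.}
Fix $\theta>0$. Choose $h\in C_c^\infty(\R^d)$ that attains the supremum in \eqref{e:observable} up to $\theta$, and replace it by its best scalar multiple. Then
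\[
\mathfrak Q':=\int f\cdot\nabla h=\int\nabla h\cdot q\nabla h\in[\Qf-\theta,\Qf].
\]
Let $\Lambda=\Lambda_{\lceil C/\eps\rceil}$, with $C$ so large that $\eps\Lambda$ covers a fixed neighbourhood of the supports of $f$ and $h$.

Let $(\mathbf g,\mathbf M)$ be the $\R^d$-valued pair whose $j$-th component is the minimiser in \eqref{e:q} with slope $e_j$. Let $\Psi$ be the primitive of $\mathbf g$ with $\sum_{x\in\Lambda}(\Psi(x)-x)=0$. Then
\[
D\Psi(x)=\mathbf M_x-\overline{\mathbf M},\qquad\overline{\mathbf M}=|\Lambda|^{-1}\sum_{y\in\Lambda}\mathbf M_y.
\]
The function $m(y)=\|\mathbf M_{0,y}\|_{L^2}$ lies in $\ell^2(\Z^d)$. So $|\E\,\mathbf M_x\cdot\mathbf M_{x'}|\le\sum_ym(y-x)m(y-x')$ tends to zero as $|x-x'|\to\infty$. It follows that $\E|\overline{\mathbf M}|^2\to0$. By Lemma~\ref{l:sublinear} and ergodicity, the variables $\delta_x=\min(1,\eps+\eps|\Psi(x)-x|)$ satisfy $\max_{x\in\Lambda}\E\delta_x\to0$.

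Choose $\beta\in C_c^\infty(\R^d,\R^d)$ equal to the identity near $0$, and define
\[
\Phi(a,a')=h(a)+\nabla h(a)\cdot\beta(a'-a),\qquad v_x=\eps^{d/2-1}\,\Phi\big(\eps\Psi^0(x),\eps\Psi(x)\big).
\]
Since $|\Psi^0(x)-x|\le2$, we have $v_x=0$ unless $\eps x$ is within $2\eps$ of the support of $h$. On a facet owned by a bond, each of $\Psi^0$ and $\Psi$ takes the same value at its two endpoints. So, for small $\eps$, $v$ is a tangent field on $K_\Lambda$.

The gradient of $\Phi$ is bounded and Lipschitz, and at $(a,a)$ it equals $(0,\nabla h(a))$. For $x\in\Lambda$ and $b=(x,y)\subset\Lambda$, the chain rule and the mean value theorem give
\begin{align*}
\big|\eps^{-d/2}Dv_x-\nabla h(\eps x)\cdot\mathbf M_x\big|&\le C\delta_x\big(|D\Psi^0(x)|+|\mathbf M_x|\big)+C|\overline{\mathbf M}|,\\
\big|\eps^{-d/2}\nabla_bv-\nabla h(\eps x)\cdot\mathbf g_b\big|&\le C(\delta_x+\delta_y)(1+|\mathbf g_b|).
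\end{align*}
By stationarity and uniform integrability, the right-hand sides tend to zero uniformly in $x$, in $L^2$ and in $L^1$ respectively. Also $\E|\mathsf p\cdot\mathbf M_x|^2=\mathsf p\cdot q\mathsf p$. Using the mean ergodic theorem for $\mathbf g$, we conclude that
\begin{equation}\label{e:testfield}
\E|Dv|^2\to\mathfrak Q',\qquad J_\eps:=v\cdot DF_\eps=\eps^{d/2}\sum_{x,i}f_i(\eps x)\nabla_{(x,x+e_i)}v\to\mathfrak Q'\quad\text{in }L^1.
\end{equation}

\medskip
\textbf{Step 3: Integration by parts.}
Let $Y_\eps=-\sum_{x\in\Lambda}\partial_xv_x$. Lemma~\ref{l:polytope}(a) gives $\E Y_\eps^2\le\E|Dv|^2$. If $\varphi\in C^1(\R)$ has bounded derivative, then integration by parts on $K_\Lambda$ gives
\begin{equation}\label{e:ibp}
\E\big(Y_\eps\varphi(F_\eps)\big)=\E\big(J_\eps\varphi'(F_\eps)\big).
\end{equation}
Taking $\varphi(t)=t$ and using \eqref{e:upper} and \eqref{e:testfield}, we find
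\[
\limsup_{\eps\to0}\E(F_\eps-Y_\eps)^2\le\Qf-2\mathfrak Q'+\mathfrak Q'\le\theta.
\]
We may thus replace $Y_\eps$ by $F_\eps$ and $J_\eps$ by $\Qf$ in \eqref{e:ibp}, with an asymptotic error of at most $C_\varphi(\sqrt\theta+\theta)$. Since $\theta$ is arbitrary,
\[
\E\big(F_\eps\varphi(F_\eps)\big)-\Qf\,\E\varphi'(F_\eps)\to0.
\]
With $\varphi(t)=t$ this gives $\E F_\eps^2\to\Qf$. In particular $(F_\eps)$ is tight and uniformly integrable. With $\varphi(t)=\e^{i\lambda t}$ we see that the characteristic function $\chi$ of any limit point solves $\chi'(\lambda)=-\lambda\Qf\chi(\lambda)$. Hence the limit is $\mathcal N(0,\Qf)$.
\end{proof}

\section{Applications to gradient Gibbs measures}\label{s:proofs}

\subsection{Existence, variance bounds and scaling limit}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:variance}]
\textbf{Step 1: The torus.}
The extension of $\mu_{N,0}$ is centred, and it is dominated by Lemma~\ref{l:domA}. If $V$ is convex, the same holds for the extension of $(\mu_{N,u},\mu_{N,u})$ by Lemmas~\ref{l:torusdensity} and~\ref{l:domB}. So Proposition~\ref{p:representation} proves Theorem~\ref{t:variance} for $\mu_{N,u}$ with $N$ large. For the finitely many remaining $N$ we need only $\eta_b\in L^2$. This follows from the density bounds of Lemmas~\ref{l:domA} and~\ref{l:torusdensity}, since $\Theta_b$ embeds in $\T_N$ for $N\ge4$.

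\medskip
\textbf{Step 2: Infinite-volume limits.}
By the same two lemmas, the densities of $\mu_{N,u}$ on a fixed box are bounded by an integrable function that does not depend on $N$. They are therefore weakly relatively compact in $L^1$. Along a subsequence, $\mu_{N,u}$ converges on all bounded measurable local functions to a shift-invariant measure $\mu$. The Gibbs kernels preserve this class of functions, so $\mu$ is a gradient Gibbs measure.

The density bounds, the tail bound $\mu(|\eta_b|>t)\le Ct^{1-2d}$ and the variance bound pass to the limit. In particular
\begin{equation}\label{e:limit}
\E_\mu|\eta_b|^d<\infty,\qquad\E_\mu|\phi(x)-\phi(0)-u\cdot x|\le C|x|^{1/2}.
\end{equation}
Almost every ergodic component of $\mu$ is a gradient Gibbs measure \cite[Theorem 14.17]{Georgii}. By \eqref{e:limit} and Lemma~\ref{l:sublinear}, almost every component is a phase with tilt $u$. This proves existence.

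\medskip
\textbf{Step 3: Monotone potentials at zero tilt.}
Take any phase with zero tilt. Its extension is ergodic. It satisfies (F1) by Lemma~\ref{l:sublinear}, and (F2) by \eqref{e:rho}. So it is centred by Proposition~\ref{p:symmetry}, and dominated by Lemma~\ref{l:domA}. Proposition~\ref{p:representation} and Theorem~\ref{t:hammock} give the variance bound and the scaling limit.

\medskip
\textbf{Step 4: Convex potentials.}
Let $V$ be convex, and let $\mu$ be the limit from Step 2. It satisfies \eqref{e:convexdensity}. Let $\mu'$ be either $\mu$ or any phase with tilt $u$. The extension of $(\mu,\mu')$ satisfies (F1) by \eqref{e:limit} and Lemma~\ref{l:sublinear}, and (F2) by Lemma~\ref{l:domB}. So it is centred.

Since $\zeta=\xi+\xi'$ is $\Tail$-measurable, the symmetry of $\xi-\xi'$ means that $\xi$ and $\xi'$ have the same law given $\Tail$. Hence $\mu'=\mu$, which proves uniqueness. Moreover, if $A$ is a tail event of $\xi$, then $A\in\Tail$. So for every bounded measurable $G$,
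\[
\E(\1_AG(\xi))=\E(\1_AG(\xi'))=\mu(A)\,\E_\mu G.
\]
Thus $\mu$ has trivial tail. It is therefore mixing, and $\mu\otimes\mu$ is ergodic.

The extension of $(\mu,\mu)$ is now ergodic and centred, and it is dominated by Lemma~\ref{l:domB}. Proposition~\ref{p:representation} gives the variance bound for $\mu$. Let $F_\eps$ and $F'_\eps$ be the observables \eqref{e:observable} of $\xi$ and $\xi'$. Let $q$ be twice the matrix \eqref{e:q} of the extension. By Theorem~\ref{t:hammock}, $F_\eps-F_\eps'$ converges in law to $\mathcal N(0,2\Qf)$, and $\E F_\eps^2\to\Qf$.

If $X$ is a limit point of $F_\eps$ and $X'$ is an independent copy, then $\E X=0$ and $X-X'\sim\mathcal N(0,2\Qf)$. Cram\'er's theorem \cite{Cramer} states that two independent random variables with a Gaussian sum are both Gaussian. Hence $X\sim\mathcal N(0,\Qf)$.
\end{proof}

\subsection{Failure of the scaling limit without monotonicity}

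\begin{proof}[Proof of Proposition~\ref{p:counter}]
Choose positive numbers $a_1,a_1',\dots,a_d,a_d'$ that are linearly independent over $\mathbb Q$, and let $\mathsf A=\{\pm a_i,\pm a_i':i\le d\}$. Choose $\delta>0$ such that every non-zero sum of two or four elements of $\mathsf A$ exceeds $4\delta$ in modulus. Let $V_0$ be a monotone potential with $\e^{-V_0}$ smooth and supported in $[-\delta,\delta]$, and define
\[
\e^{-V(s)}=\sum_{a\in\mathsf A}\e^{-V_0(s-a)}.
\]
A gradient field with all $V(\eta_b)$ finite splits uniquely as $\eta=\alpha+\eta^0$, with $\alpha_b\in\mathsf A$ and $|\eta^0_b|\le\delta$. The sum of $\alpha$ around a plaquette has modulus at most $4\delta$, so it vanishes. Thus $\alpha$ and $\eta^0$ are both gradient fields.

Let $X_i(n)$, for $i\le d$ and $n\in\Z$, be independent with values in $\{a_i,-a_i'\}$ and mean zero. Set $\alpha_{(x,x+e_i)}=X_i(x_i)$. We claim that any $\mathsf A$-valued gradient field $\alpha'$ that agrees with $\alpha$ outside a box equals $\alpha$.

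Let $\pi_i$ be the $\mathbb Q$-linear map that sends $a_i$ and $-a_i'$ to $1$ and the other generators to $0$. Consider a long segment in direction $e_i$ through the box. The fields $\alpha$ and $\alpha'$ have the same sum along it, because its endpoints can be joined outside the box. On this segment $\pi_i\alpha_b=1\ge\pi_i\alpha_b'$. Hence $\alpha_b'\in\{a_i,-a_i'\}$ on all bonds in direction $e_i$. By linear independence, the plaquette condition now forces $\alpha'$ to agree on opposite sides of every plaquette. So $\alpha'_{(x,x+e_i)}$ depends only on $x_i$, and the claim follows.

Let $\eta^0$ be independent of $\alpha$ and distributed according to a phase with zero tilt for $V_0$. By the claim, the law of $\alpha+\eta^0$ is a gradient Gibbs measure for $V$. It is shift-invariant, with zero tilt and bounded gradients. The shift by $(1,\dots,1)$ acts on $\alpha$ as a Bernoulli shift. So $\alpha$ is weakly mixing, and $\alpha+\eta^0$ is ergodic.

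Take $f=(f_1,0,\dots,0)$ with $f_1\ge0$ and $f_1\not\equiv0$. The contribution of $\eta^0$ to $F_\eps$ is tight by Theorem~\ref{t:variance}. By the classical central limit theorem, $\eps^{(d-1)/2}$ times the contribution of $\alpha$ converges to a centred Gaussian with variance
\[
\Var(X_1(0))\int_\R\Big(\int_{\R^{d-1}}f_1(t,y)\,\d y\Big)^2\d t>0.
\]
Hence $(F_\eps)$ is not tight.
\end{proof}

\end{document}
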